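\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathfrak{v}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
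\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{\large\bf Limits of scalar curvature measures under lower Ricci bounds\\ and the sharp form of the energy identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Hess-Schrader-Uhlenbrock inequality uses only a lower bound for the Ricci curvature measure. We determine how the trace of this measure behaves under non-collapsed Gromov-Hausdorff convergence of $n$-manifolds with Ricci curvature bounded below. On the regular set its limit depends only on the limit space. In particular, the total scalar curvature is continuous at smooth limits. On the singular set the limit has an $\cH^{n-2}$-density between $4\pi(1-\Theta)$ and $2\pi(\Theta^{-1}-\Theta)$, where $\Theta$ is the volume density, and all these values occur. This settles Naber's energy identity conjecture: the conjectured density is the sharp lower bound, but equality can fail in every dimension $n\geq3$.
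\end{abstract}

\section{Statement of Main Theorem}

\subsection{Framework}

Let $(M,g)$ be a complete Riemannian manifold of dimension $n\geq3$ without boundary, with volume measure $\vol$ and scalar curvature $R=\tr\Ric$. Let $P_t$, $P_t^{\rm B}$ and $P_t^{\rm HK}$ be the semigroups of the Laplacian on functions and of the Bochner and Hodge-Kodaira Laplacians on $1$-forms. If $\Ric\geq K$, the Hess-Schrader-Uhlenbrock inequality \cite{HSU} gives $|P_t^{\rm HK}\omega|\leq e^{-Kt}P_t|\omega|$. Kuwae \cite{Ku} proved its analogue on the tamed spaces of \cite{ERST}, using the Ricci curvature measure of Gigli \cite{Gi} and Braun \cite{Br}. That measure charges no polar set. Thus it vanishes on a two-dimensional cone, although every smoothing of the cone has curvature near the tip. We ask which part of the curvature is determined by a limit space, and what the remaining part can be.

\begin{assumption}\label{asmp}
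The pointed $n$-manifolds $(M_j,p_j)$ satisfy $\Ric\geq-(n-1)$ and $\vol_j(B_1(p_j))\geq v>0$, and converge to $(X,p)$ in the pointed Gromov-Hausdorff sense.
\end{assumption}

Put $\mu_j:=R_j\vol_j$. Let $\omega_l$ be the volume of the unit ball of $\R^l$, and set
\[
\cV(x,r):=\frac{\cH^n(B_r(x))}{\omega_nr^n},\quad \Theta(x):=\lim_{r\to0}\cV(x,r),\quad \cR:=\{\Theta=1\},\quad \cS:=X\setminus\cR .
\]
Let $\cC_\beta$ be the product of $\R^{n-2}$ with the flat cone of angle $2\pi\beta$. Its \emph{axis} is $\R^{n-2}\times\{\text{tip}\}$. Cheeger-Jiang-Naber \cite[Section~1]{CJN} proved that each set $\{\Theta\leq1-\eps\}$ is $(n-2)$-rectifiable with locally finite $\cH^{n-2}$-measure, and that at $\cH^{n-2}$-a.e.\ $x$ the only tangent cone is $\cC_{\Theta(x)}$.

\subsection{Main Results}

\begin{thm}[Sharp form of the energy identity]\label{thm:main}
Under Assumption~\ref{asmp},
\begin{equation}\label{eq:morrey}
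|\mu_j|(B_r(x))\leq C(n,v)r^{n-2}\qquad(x\in B_1(p_j),\ r\leq1),
\end{equation}
so $(\mu_j)$ subconverges weakly. Every subsequential limit $\mu$ has the following properties.
\begin{enumerate}
\item[\rm(i)] The restriction ${\bf R}_X:=\mu|_{\cR}$ depends only on the metric space $X$, and not on the approximating sequence.
\item[\rm(ii)] $\mu|_{\cS}=\e\,\cH^{n-2}|_{\cS}$, where
\begin{equation}\label{eq:main}
4\pi(1-\Theta)\ \leq\ \e\ \leq\ 2\pi\bigl(\Theta^{-1}-\Theta\bigr)\qquad\cH^{n-2}\text{-a.e.}
\end{equation}
\end{enumerate}
For every $n\geq3$ and $\beta\in\,]0,1[$, each constant between $4\pi(1-\beta)$ and $2\pi(\beta^{-1}-\beta)$, endpoints included, occurs as $\e$ for some sequence converging to $\cC_\beta$.
\end{thm}

Naber's energy identity conjecture \cite[Conjecture~2.20]{Na} predicts that $\mu_j$ converges and that $\e$ is the Gauss-Bonnet value, which is $4\pi(1-\Theta)$ in our normalization. Theorem~\ref{thm:main} proves the convergence on $\cR$ and one inequality on $\cS$. It disproves the other inequality and finds the exact size of the possible defect. The conjecture also predicts a form for ${\bf R}_X$; see Example~\ref{ex:cantor}.

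Under a lower bound on the \emph{sectional} curvature, \eqref{eq:morrey} is due to Petrunin \cite{Pe}, and Lebedeva-Petrunin \cite{LP} proved that the whole limit $\mu$ depends only on $X$. This is the closest earlier result, and by the last assertion it does not extend to Ricci bounds. The preliminary bound \eqref{eq:morrey} is the non-collapsed form of Yau's problem \cite[Conjecture~2.18]{Na}. It is needed to state the theorem, and we obtain it along the way. Jiang-Naber \cite{JN} bounded $\int|\Ric|^q$ for $q<1$, and Jiang-Liu \cite{JL} treated $q=1$ for K\"ahler manifolds. Hao-Zhu \cite{HZ} and Xu \cite{Xu} showed that the volume assumption cannot be dropped.

\begin{cor}\label{cor:main}
Suppose Assumption~\ref{asmp}.
\begin{enumerate}
\item[\rm(i)] If $\cH^{n-2}(\cS)=0$, then $\mu_j\to{\bf R}_X$. If $X$ is a smooth Riemannian manifold, then $R_j\vol_j\to R_X\vol_X$. If it is also compact, then $\int R_j\,d\vol_j\to\int R_X\,d\vol_X$.
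\item[\rm(ii)] $\int_{\cS\cap B_1(p)}(1-\Theta)\,d\cH^{n-2}\leq C(n,v)$.
\item[\rm(iii)] If $\Ric_j\geq K$ and $X$ is a closed Einstein manifold with constant $K$, then $\int|\Ric_j-Kg_j|\,d\vol_j\to0$, and $\|P_t^{\rm HK}-e^{-Kt}P_t^{\rm B}\|_{L^\infty\to L^1}\to0$ on $M_j$ for every $t>0$.
\end{enumerate}
\end{cor}

Assertion (i) is the analogue of Colding's volume convergence \cite{Co} for the Einstein-Hilbert functional. Assertion (ii) is a Dini-type estimate of the kind that is derived from the conjecture in \cite[Section~2.3]{Na}.

We first show that, on an almost Euclidean ball, $R$ agrees with the Bochner energy density of a harmonic chart up to a small \emph{relative} error. The chart can degenerate, but at most of the curvature it does so in only two directions, and these are handled by the Gauss-Bonnet formula. This gives (i). For (ii) we follow a cone from large to small scales. When its density grows by $d\beta$, it sheds the curvature $4\pi\,d\beta$, and the area of its axis grows by a factor between $1$ and $1+d\beta/\beta$. The two extremes integrate to \eqref{eq:main}.

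Several ingredients come from earlier work. The transformation theorem, cone splitting with linear error and the idea of non-degeneration along necks are from \cite{CN,CJN}. Averaging density drops against a measure is from \cite{NV}. The Gauss-Bonnet formula on level sets of harmonic maps is used in \cite{CCT,St}. The monotonicity in Lemma~\ref{lem:blowup} is that of generalized varifolds \cite{AS}.

\section{Preliminaries}\label{sec:prelim}

Put $k:=n-2$. In Sections~\ref{sec:prelim}--\ref{sec:cones} we work in regions where $\Ric\geq0$ and $\cV\geq v$. Section~\ref{sec:proof} reduces the theorem to this case. On a manifold we write $\mu:=R\vol\geq0$ and omit $\vol$ from integrals. Constants $c,C$ depend on $n,v$, and $\Psi(t)$ denotes a quantity tending to $0$ with $t$. Sums over radii run over dyadic radii.

We use freely the Bishop-Gromov, Sobolev, Poincar\'e and Cheng-Yau inequalities and the bound $Cd^{-k}$ for Dirichlet Green functions of balls. From \cite{Co,CC1,CC2} we use volume convergence, the volume cone and splitting theorems, the existence of harmonic splitting maps, and the fact that limit spaces have no boundary. Locally bounded harmonic functions on converging manifolds subconverge locally uniformly to a harmonic function, with gradients converging strongly and Hessians weakly in $L^2_{\rm loc}$. Every harmonic function on a limit ball is such a limit on smaller balls \cite{Ho,AH}.

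\subsection{Harmonic functions}

Put $\phi_{x,r}:=\min\{1,(2-2d(x,\cdot)/r)_+\}$ and
\begin{gather*}
\nu(f,h):=\langle\nabla^2f,\nabla^2h\rangle+\Ric(\nabla f,\nabla h),\\
N_{x,r}(f,h):=r^{-k}\int\phi_{x,r}\,\nu(f,h),\qquad \|f\|_{x,r}^2:=\fint_{B_r(x)}|\nabla f|^2,\qquad\|f\|_{x,0}:=|\nabla f|(x).
\end{gather*}
We write $\nu(f)=\nu(f,f)$ and $N_{x,r}(f)=N_{x,r}(f,f)$, and sum over the components if $f$ is a tuple. For harmonic functions, $\nu(f,h)=\frac12\Delta\langle\nabla f,\nabla h\rangle=\dv(\nabla^2f(\nabla h))$. The Bochner formula gives \eqref{eq:cacc}, and the Kato and Poincar\'e inequalities give \eqref{eq:kato}:
\begin{align}
\int\phi^2\nu(f)&\leq C\int\bigl(|\nabla\phi|^2|\nabla f|^2+\phi^2(\Delta f)^2\bigr),\label{eq:cacc}\\
\inf_{a\in\R}\fint_{B_r(x)}(|\nabla f|-a)^2&\leq Cr^2\fint_{B_r(x)}|\nabla^2f|^2.\label{eq:kato}
\end{align}

\begin{lem}\label{lem:green}
Let $f$ be harmonic on $B_{2r}(x)$ with $|\nabla f|\leq C$, and let $0\leq s\leq r/2$. Let $\cG_s$ be the Dirichlet Green function of $B_r(x)$ with its pole averaged over $B_s(x)$. Then
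\[
\|f\|_{x,r}^2-\|f\|_{x,s}^2=2\int\cG_s\,\nu(f)+O\bigl(N_{x,2r}(f)^{1/2}\bigr),\qquad 0\leq\int\cG_s\,\nu(f)\leq C\sum_{s\leq t\leq2r}N_{x,t}(f).
\]
\end{lem}
\begin{proof}
On $B_r(x)$, $|\nabla f|^2$ is a harmonic function $h$ minus the Green potential of $2\nu(f)$. By the Poincar\'e inequality, the mean of $|h-\|f\|_{x,r}^2|$ is $O(N_{x,2r}(f)^{1/2})$. The same bound then holds pointwise on $B_{r/2}(x)$. Finally, $\cG_s\leq C\max\{s,d(x,\cdot)\}^{-k}$.
\end{proof}

\subsection{Conical functions}

For $d=d(x,\cdot)$ consider the measure $\sigma_x:=n\vol-\Delta(d^2/2)\geq0$. For a.e.\ $s$,
\begin{equation}\label{eq:sigma}
\sigma_x(B_s(x))=-\omega_ns^{n+1}\partial_s\cV(x,s).
\end{equation}
Put $D(x,r):=\cV(x,4r)-\cV(x,8r)\geq0$. Sums of $D(x,r)$ over $r$ telescope. Put also $\nu^\circ(b):=|\nabla^2b-g|^2+\Ric(\nabla b,\nabla b)$.

\begin{lem}\label{lem:cone}
Let $b=b_{x,r}$ solve $\Delta b=n$ on $B_{4r}(x)$ with boundary values $d^2/2$. Normalize $r=1$, and put $D=D(x,1)$ and $P=|\nabla b|^2-2b$.
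\begin{enumerate}
\item[\rm(i)] $|b-d^2/2|\leq\Psi(D)$ on $B_2(x)$, and $\int_{B_2(x)}(|P|+\nu^\circ(b))\leq CD$.
\item[\rm(ii)] For fixed $\chi\in C_c^\infty(]0,2[)$,
\[
\int\chi(d)\,\nu^\circ(b)=\int\bigl((1-n)\chi(d)-d\,\chi'(d)\bigr)\,d\sigma_x+O(\Psi(D)D).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $q=b-d^2/2$. Then $\Delta q=\sigma_x$, and $\sigma_x(B_4)\leq CD$ by \eqref{eq:sigma}. The usual estimate for measure data, obtained by testing with truncations of $q$, gives $\|q\|_{W^{1,1}}\leq CD$. On $B_3$ we have $|\nabla b|\leq C$, hence $|q|\leq\Psi(D)$ on $B_{5/2}$. Now (i) follows from
\[
P=2d\langle\nabla d,\nabla q\rangle-2q+|\nabla q|^2,\qquad\tfrac12\Delta P=\nu^\circ(b),
\]
by using a cut-off function with bounded Laplacian.

Write $\equiv$ for equality up to $O(\Psi(D)D)$. Testing $\Delta q=\sigma_x$ with a cut-off multiple of $q$ gives $\int_{B_2}(q^2+|\nabla q|^2+P^2)\equiv0$. Also $\int_{B_2}|q|\,d\sigma_x\equiv0$. Hence, when a radial function is integrated by parts against $q$, we may use the Euclidean formulas. Let $\Delta_0$ be the Euclidean radial Laplacian. Replacing $\chi(d)$ by $\chi(\sqrt{2b})$ in the first step, we get
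\begin{align*}
\int\chi\,\nu^\circ(b)&\equiv\frac12\int P\,\Delta_0\chi\equiv-\int q\,(n+1+d\,\partial_d)\Delta_0\chi\\
&=-\int q\,\Delta_0(n-1+d\,\partial_d)\chi\equiv-\int(n-1+d\,\partial_d)\chi\,d\sigma_x.\qedhere
\end{align*}
\end{proof}

\subsection{A Gauss-Bonnet identity}

Let $u=(u_1,\dots,u_k)$ satisfy $|\nabla u|\leq C$ and $w:=|du_1\wedge\dots\wedge du_k|>0$. Let $e_1,\dots,e_n$ be an orthonormal frame whose first $k$ vectors are the Gram-Schmidt orthonormalization of $\nabla u_1,\dots,\nabla u_k$. Put
\[
Y:=-2w\sum_{i=1}^n(\dv e_i)\,e_i,\qquad\cK[u]:=\dv Y .
\]
If $T$ is a constant lower triangular matrix with positive diagonal, then $\cK[Tu]=\det T\,\cK[u]$.

\begin{lem}\label{lem:GB}
Rotating $(e_{n-1},e_n)$ by an angle $\theta$ changes $Y^\flat$ by $\pm2*(du_1\wedge\dots\wedge du_k\wedge d\theta)$, so $\cK[u]$ depends only on $u$. Moreover,
\[
|\cK[u]-wR|\leq C|\nabla^2u|^2/w,\qquad|du(Y)|\leq C|\nabla^2u|.
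\]
\end{lem}
\begin{proof}
Put $\alpha_i=\langle\nabla_{e_i}e_{n-1},e_n\rangle$. All other connection coefficients, and $\nabla\log w$, are $O(|\nabla^2u|/w)$. This gives the last inequality. For $i\in\{n-1,n\}$ put $\tau_i=\sum_{a\leq k}\langle\nabla_{e_a}e_i,e_a\rangle$. Then
\[
\dv e_{n-1}=\alpha_n+\tau_{n-1},\qquad\dv e_n=-\alpha_{n-1}+\tau_n .
\]
A rotation replaces $\alpha$ by $\alpha+d\theta$, which proves the first assertion. The commutation formula gives
\[
w^{-1}\dv Y=R+\sum_i\bigl[\tr(\nabla e_i\circ\nabla e_i)-(\dv e_i)^2-2(\dv e_i)\,e_i(\log w)\bigr].
\]
The terms of $\sum_i\tr(\nabla e_i\circ\nabla e_i)$ that contain $\alpha$ are
$\alpha_{n-1}^2+\alpha_n^2+2\sum_{a\leq k}\alpha_a\langle[e_n,e_{n-1}],e_a\rangle$.
The last sum vanishes, because $e_{n-1},e_n$ are tangent to the level sets of $u$. Their flows preserve $du_1\wedge\dots\wedge du_k$, so $e_i(\log w)=-\tau_i$ for $i\in\{n-1,n\}$. Thus $\alpha$ occurs only in the expressions $(\dv e_i-\tau_i)^2-(\dv e_i)^2+2\tau_i\dv e_i=\tau_i^2$, where it cancels.
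\end{proof}

\subsection{Partitions of unity}\label{subsec:part}

A \emph{test function at $(x,r)$} is a function $\chi$ supported in $\bar B_{4r}(x)$ with $|\chi|+r|\nabla\chi|\leq1$. Suppose that dyadic radii $s_y\leq r$, bounded away from $0$, are assigned to some points $y$ of a bounded set. Choosing the largest balls first, we obtain finitely many disjoint balls $B_{s_i}(y_i)$, $s_1\geq s_2\geq\cdots$, whose doubles contain all these points. With $\phi_i=\phi_{y_i,4s_i}$ put
\[
\chi_i:=\phi_i\prod_{l<i}(1-\phi_l),\qquad\psi:=\prod_l(1-\phi_l).
\]
Then $\psi+\sum\chi_i=1$, and $\psi$ vanishes at each point that has a radius. Since $|\nabla\chi_i|\leq C\sum_{s\geq s_i}s^{-1}\leq C/s_i$, the function $c\chi\chi_i$ is a test function at $(y_i,s_i)$. We call this the \emph{partition associated with} $(s_y)$.

\section{Harmonic charts}\label{sec:charts}

\begin{defn}
An \emph{$\eps$-chart} is a harmonic map $V:B_4(p)\to\R^n$ such that $\cV(p,4)\geq1-\eps$, the Gram matrix $G_{ij}=\langle\nabla V_i,\nabla V_j\rangle$ has mean $I$, and $\cE:=\int_{B_4(p)}\nu(V)\leq\eps^n$. Charts on other balls are defined by scaling.
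\end{defn}

In Sections~\ref{sec:charts} and~\ref{sec:scal}, $o(1)$ tends to $0$ with $\eps$, uniformly in the chart, the point and the radius. The number $\eps$ is small in terms of all other fixed parameters. We assume $\cE>0$, since otherwise the ball is flat.

Let $U$ be the span of $V_1,\dots,V_n$ modulo constants. For $x\in B_2(p)$ and dyadic $r\leq1$, let $V_{x,r}$ be a basis of $U$ that is orthonormal for $\|\cdot\|_{x,r}$ and vanishes at $x$. Put $\nu_{x,r}:=\nu(V_{x,r})$ and $E(x,r):=N_{x,r}(V_{x,r})$. The transformation theorem (\cite[Theorem~7.2]{CJN}, \cite[Proposition~3.13]{BNS}) says that $V_{x,r}$ is an $o(1)$-splitting map on $B_r(x)$. Hence
\begin{equation}\label{eq:transf}
E(x,r)=o(1),\qquad\|f\|_{x,r/2}=(1+o(1))\|f\|_{x,r}\quad(f\in U).
\end{equation}
For fixed $L$ with $Lr\leq1$, the map $V_{x,r}$ is $C$-Lipschitz on $B_{Lr}(x)$ and distorts distances there by $o(r)$. In particular, $V$ is injective on these balls.

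It is also a local diffeomorphism. Indeed, if $f\in U$ and $\|f\|_{y,r}=1$, then
\begin{equation}\label{eq:pointwise}
|\nabla f|(y)\geq c(1+\cM)^{-o(1)},\qquad\cM:=\sup_{s\leq r}r^2\fint_{B_s(y)}\nu(f).
\end{equation}
To see this, let $r=1$ and $s\simeq c_1/(1+\cM)$ with $c_1$ small. By \eqref{eq:transf}, $\|f\|_{y,s}\geq s^{o(1)}$. The sum of $N_{y,t}(f/\|f\|_{y,s})$ over $t\leq2s$ is therefore at most $Cc_1$, and Lemma~\ref{lem:green} applies.

\begin{defn}
Put
\[
\bar E(x,r):=\max\Bigl\{r\cE,\ \max_{r\leq s\leq1}\frac rsE(x,s)\Bigr\},\qquad m(x,r):=r^k\bar E(x,r).
\]
We call $(x,r)$, or $B_r(x)$, \emph{critical} if $r\leq\eps$ and $\bar E(x,r)\leq2E(x,r)$.
\end{defn}

We have $\bar E(x,r)=\max\{E(x,r),\bar E(x,2r)/2\}$. The values of $\bar E$ at comparable radii and at points within a comparable distance are comparable. On a given manifold $E(x,r)=O(r^2)$, so critical radii are bounded away from $0$. In the rest of this section $x\in B_{3/2}(p)$ and $r\leq\eps$. In the proofs we rescale to $r=1$ and write $V=V_{x,r}$, with Gram matrix $G$.

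\begin{lem}\label{lem:camp}
Fix $L\geq4$. Let $h$ be harmonic on $B_{Lr}(x)$ and orthogonal to $U$ for $\|\cdot\|_{x,r}$. With $C$ independent of $L$,
\[
\|h\|_{x,s}\leq\frac{Cs}{Lr}\|h\|_{x,Lr}\quad(r\leq s\leq Lr),\qquad\|h\|_{x,Lr}^2\leq C(Lr)^2\fint_{B_{Lr}(x)}|\nabla^2h|^2 .
\]
\end{lem}
\begin{proof}
Normalize $\|h\|_{x,L}=1$. As $\eps\to0$, $h$ subconverges to a Euclidean harmonic function whose gradient vanishes at $0$. This gives the first inequality for every fixed $s\in\,]0,L]$. In particular $\|h\|_{x,cL}\leq1/4$. So $|\nabla h|$ is at a definite distance from the constants, and \eqref{eq:kato} gives the second inequality.
\end{proof}

\begin{lem}\label{lem:blowup}
Let $r=1$ and $\bar E=\bar E(x,r)$. For fixed $L$,
\begin{equation}\label{eq:liouville}
\int_{B_L(x)}|G-I|^2(1+|G^{-1}|)^L=o(\bar E).
\end{equation}
As $\eps\to0$, the measures $V_*(\nu(V_i,V_j)\vol)/\bar E$ subconverge to a non-negative definite matrix measure $\rho$ on $\R^n$ with
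\begin{equation}\label{eq:bianchi}
\dv\rho=\tfrac12\nabla\tr\rho,\qquad\tr\rho(B_s)\leq Cs^{n-1}\quad(s\geq1).
\end{equation}
The function $s^{-k}\tr\rho(B_s(y))$ is non-decreasing in $s$. For $y=0$ it is constant on $]0,2[$ if $\sum z_iz_j\rho_{ij}=0$ on $B_2$.
\end{lem}
\begin{proof}
The definition of $\bar E$ gives $\int_{B_s}\nu(V)\leq Cs^{n-1}\bar E$ for fixed $s\geq1$. Put $h=(G-I)/\sqrt{\bar E}$. Then $h$ has mean $0$ on $B_1$, and $\fint_{B_s}|\nabla h|^2\leq C/s$. Its harmonic replacement $h_s$ on $B_s$ satisfies $|\nabla h_s|^2\leq C/s$ on $B_{s/2}$. The difference $h-h_s$ is bounded in $W_0^{1,2}(B_s)$, and its Laplacian is $O(\sqrt{\bar E})$ in $L^1$. So it tends to $0$ in $L^1$, and hence in $L^2$. Letting $\eps\to0$ and then $s\to\infty$ proves \eqref{eq:liouville} without the weight.

By \eqref{eq:pointwise} the weight is at most $C(1+\cM)^{1/2}$, where $\cM$ is the local maximal function of $\nu(V)$. By the weak type inequality, the set $\{\cM>t\}$ contributes at most $C_Lt^{-1/2}\bar E$. Letting $t\to\infty$ gives \eqref{eq:liouville}.

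Let $\varphi\in C_c^\infty(\R^n)$, and let $\chi$ be its Euclidean Laplacian. Subscripts on $\varphi,\chi$ denote partial derivatives evaluated at $V$. Since $\Delta(\varphi\circ V)=G_{ij}\varphi_{ij}$,
\[
2\int\varphi(V)\,\nu(V_i,V_j)=\int(G_{ij}-\delta_{ij})\chi(V)+o(\bar E).
\]
Harmonicity gives $\int G_{ij}\chi_j=0$, and a change of variables gives $\int\chi_i\sqrt{\det G}=0$. Therefore
\[
\int(G_{ij}-\delta_{ij})\chi_j=-\int\chi_i=\frac12\int\tr(G-I)\,\chi_i+o(\bar E).
\]
The last two displays imply \eqref{eq:bianchi}. Testing \eqref{eq:bianchi} with the vector field $f(|z|/s)z$, where $f$ is a non-increasing cut-off function, gives
\[
s\,\partial_s\Bigl(s^{-k}\int f(|z|/s)\,d\tr\rho\Bigr)=-2s^{-k-1}\int f'(|z|/s)\frac{z_iz_j}{|z|}\,d\rho_{ij}\geq0 .
\]
The same computation applies at any centre.
\end{proof}

\begin{lem}\label{lem:critical}
There is a dyadic $K_0=K_0(n)\geq16$ such that every critical $(x,r)$ has the following properties.
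\begin{enumerate}
\item[\rm(i)] For fixed $\tau\leq1$ and $y\in B_r(x)$, $\bar E(y,\tau r)\leq C\bar E(x,r)$, with $C$ independent of $\tau$.
\item[\rm(ii)] $N_{x,K_0r}\geq cE(x,r)\|\cdot\|_{x,r}^2$ on some two-dimensional subspace $U''\subset U$.
\item[\rm(iii)] If $D(x,4r)\leq cE(x,r)$, then $(x,r/2)$ is critical.
\end{enumerate}
Moreover, for every $x$,
\begin{equation}\label{eq:noncrit}
\sum_{r\leq1,\ (x,r)\text{ not critical}}E(x,r)=o(1).
\end{equation}
\end{lem}
\begin{proof}
Assertion (i) follows from the monotonicity in Lemma~\ref{lem:blowup}.

If (ii) fails for a given $K_0$ and all $c$, we obtain a limit with $\rho=(\tr\rho)\,a\otimes a$ on $B_{K_0}$, for a constant unit vector $a$. By \eqref{eq:bianchi}, $\tr\rho$ has constant density there. By criticality this density is at least $c(n)$. For large $K_0$ this contradicts the growth bound.

To prove (iii), suppose that $D(x,4r)=o(\bar E)$ along a sequence, and let $b=b_{x,4r}$. On $B_8$ write
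\[
b=\tfrac12|V+a|^2+h+l+\text{const},
\]
where $l\in W_0^{1,2}(B_8)$ solves $\Delta l=n-\tr G$, and $h$ is harmonic, vanishes at $x$ and is orthogonal to $U$. Then $a\to0$, and $\|l\|_{W^{1,2}}=o(\sqrt{\bar E})$ by \eqref{eq:liouville}. We have
\begin{equation}\label{eq:hess}
\nabla^2(h+l)=(\nabla^2b-g)+\Bigl(g-\sum dV_i\otimes dV_i\Bigr)-\sum(V_i+a_i)\nabla^2V_i .
\end{equation}
So \eqref{eq:cacc} and Lemma~\ref{lem:camp} give $\|h\|_{x,4}\leq C\sqrt{\bar E}$. Let $h_\infty$ be a limit of $h/\sqrt{\bar E}$. Insert the decomposition of $b$ into $P=|\nabla b|^2-2b$ and divide by $\sqrt{\bar E}$. Lemma~\ref{lem:cone}(i) and \eqref{eq:liouville} show that $z\cdot\nabla h_\infty-h_\infty$ is constant. Thus $h_\infty$ is affine, hence zero.

By \eqref{eq:cacc}, $\int_{B_2}\nu(h+l)=o(\bar E)$. Together with \eqref{eq:hess} and $\nabla b=\sum(V_i+a_i)\nabla V_i+\nabla(h+l)$, this gives $\sum z_iz_j\rho_{ij}=0$ on $B_2$. So $E(x,r/2)/E(x,r)\to1$. Since $\bar E(x,r/2)\leq\max\{E(x,r/2),E(x,r)\}$, assertion (iii) follows.

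In \eqref{eq:noncrit}, the radii $r>\eps$ contribute at most $C\eps^{-k-1}\cE\leq C\eps$. Along a run of consecutive non-critical radii below $\eps$, $\bar E$ is halved at each step. A run that begins at the top contributes $o(1)$. By (iii), a run that follows a critical radius $r$ contributes at most $CD(x,4r)$. These terms add up to $o(1)$.
\end{proof}

Fix a large dyadic $L$. Let $\delta(x,r)$ be the infimum of $N_{x,Lr}(h)$ over all $k$-tuples $h$ of harmonic functions on $B_{Lr}(x)$ that are orthonormal for $\|\cdot\|_{x,r}$. Put $H_f(x,r):=r\fint_{B_{K_0r}(x)}|\nabla^2f|$.

\begin{lem}\label{lem:key}
Let $(x,r)$ be critical. The following hold with $C$ independent of $L$, where $E,\delta,H_f$ and $\|\cdot\|$ are taken at $(x,r)$.
\begin{enumerate}
\item[\rm(i)] $N_{x,K_0r}\leq C(\delta+E/L)\|\cdot\|^2$ on some $k$-dimensional subspace $U'\subset U$.
\item[\rm(ii)] $N_{x,r}(f)\leq C\delta\|f\|^2+CH_f^2/E+CL^{-2}N_{x,Lr}(f)$ for all $f\in U$.
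\end{enumerate}
\end{lem}
\begin{proof}
Write $N=N_{x,K_0r}$ and $N_L=N_{x,Lr}$. On $U$ we have $N\leq CE\|\cdot\|^2$ and $N_L\leq CLE\|\cdot\|^2$. So we may assume that $\delta/E$ is small. Let $h$ lie in the span of an almost minimizing tuple, and let $f'$ be its orthogonal projection to $U$. By Lemma~\ref{lem:camp} and \eqref{eq:cacc},
\[
\|h-f'\|^2+N(h-f')\leq CL^{-2}\bigl(\delta\|h\|^2+N_L(f')\bigr).
\]
The projection is thus almost isometric, and on its image $U'$,
\[
N(f')\leq C\delta\|f'\|^2+CL^{-2}N_L(f').
\]
This gives (i). By Lemma~\ref{lem:critical}(ii), $U'$ is uniformly transversal to $U''$. Write $f=f'+f''$ accordingly. Since $N_L(f'')\leq CLN(f'')$,
\[
N(f')\leq C\delta\|f\|^2+CL^{-2}N_L(f)+CL^{-1}N(f'').
\]
Integration by parts in $\nu(f,f'')=\dv(\nabla^2f(\nabla f''))$ gives $|N(f,f'')|\leq CH_f\|f''\|\leq CH_f(N(f'')/E)^{1/2}$. Hence $N(f'')^{1/2}\leq CH_fE^{-1/2}+N(f')^{1/2}$. For large $L$ these inequalities imply (ii).
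\end{proof}

\section{Scalar curvature in a chart}\label{sec:scal}

\begin{prop}\label{prop:chart}
Fix $\xi\in\,]0,1/12]$. If $\eps$ is small, $r\leq\eps$ and $d(p,x)+100r\leq3/2$, then every test function $\chi$ at $(x,r)$ satisfies
\begin{equation}\label{eq:chart}
\Bigl|\int\chi\,(R-\nu_{x,r})\Bigr|\leq\xi\,m(x,r).
\end{equation}
In particular,
\begin{equation}\label{eq:two}
\mu(B_{2r}(x))\leq Cm(x,r),\qquad\mu(B_r(x))\geq m(x,r)/4\ \text{ if $(x,r)$ is critical}.
\end{equation}
\end{prop}
\begin{proof}
On a given manifold \eqref{eq:chart} holds for very small $r$, since its left side is $O(r^n)$ and $m\geq\cE r^{n-1}$. By induction we may use \eqref{eq:two} for centres in $B_{40r}(x)$ and radii at most $r/2$. Put $\gamma=L^{-1/2}$. The constants $C$ below do not depend on $L$ or $\xi$.

\step{Step 1: packing estimates.} Let $(x',r')$ be $(x,r)$, or satisfy $x'\in\bar B_{4r}(x)$ and $r'\leq r/K_0$. Let $B_{s_i}(y_i)$ be disjoint critical balls with $y_i\in\bar B_{4r'}(x')$ and $s_i\leq r'/K_0$. Write $m_i=m(y_i,s_i)$ and $m'=m(x',r')$. Let $\sum'_t$ run over those $t\in[s_i,r'/K_0]$ for which $(y_i,t)$ is critical. We claim that
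\begin{equation}\label{eq:pack}
\begin{gathered}
\sum_im_i\leq Cm',\qquad\sum_im_i{\sum_t}'\delta(y_i,t)=o(m'),\\
\sum_im_i{\sum_t}'\frac{H_f(y_i,t)^2}{E(y_i,t)}\leq C\int_{B_{6r'}(x')}|\nabla^2f|^2 .
\end{gathered}
\end{equation}
The first estimate follows from \eqref{eq:two}. So does its local form
\begin{equation}\label{eq:localpack}
\sum\{m_i: y_i\in B_t(z),\ s_i\leq t\}\leq Cm(z,t).
\end{equation}

Let $(y,t)$ be critical, and use $V_{y,t}$ as coordinates on $B_t(y)$. The $\tau t$-neighbourhood of a $(k-1)$-plane is covered by $C\tau^{1-k}$ balls of radius $\tau t$. By Lemma~\ref{lem:critical}(i) and \eqref{eq:two}, its $\mu$-measure is at most $C\tau\mu(B_t(y))$. Choose $\tau=\tau(n)$ with $C\tau\leq1/2$. We can then pick $z_0,\dots,z_k\in B_t(y)$, each $\tau t$-far from the affine span of its predecessors, at which $D(\cdot,Lt)$ is at most four times its $\mu$-mean. The harmonic functions $(b_{z_a,Lt}-b_{z_0,Lt})/t$ are close to uniformly independent affine functions. Lemma~\ref{lem:cone}(i) gives
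\[
\delta(y,t)\leq C_L\fint_{B_t(y)}D(z,Lt)\,d\mu(z).
\]
By \eqref{eq:two} and \eqref{eq:localpack}, the second sum in \eqref{eq:pack} is at most $C_L\int_{B_{5r'}(x')}\sum_tD(z,Lt)\,d\mu=o(m')$.

For each $t$, let $Z_t$ be a maximal $t$-separated set of those $y_i$ for which $t$ occurs in $\sum'$. By \eqref{eq:localpack}, the third sum is at most
\begin{equation}\label{eq:carleson}
C\sum_t\sum_{y\in Z_t}t^n\Bigl(\fint_{B_{2K_0t}(y)}|\nabla^2f|\Bigr)^2 .
\end{equation}
If $y\in Z_t\cap B_s(z)$ and $t\leq s$, then \eqref{eq:transf} and criticality give
\[
\int_{B_t(y)}\nu_{z,s}\geq c(t/s)^{3/2}t^k\bar E(z,s),\qquad\text{while}\qquad\int_{B_{2s}(z)}\nu_{z,s}\leq Cs^k\bar E(z,s).
\]
So $\#(Z_t\cap B_s(z))\leq C(s/t)^{n-1/2}$, and $\sum_{t\leq s}t^n\#(Z_t\cap B_s(z))\leq Cs^n$. Carleson's embedding theorem for the doubling measure $\vol$ now bounds \eqref{eq:carleson} as claimed.

\step{Step 2: split balls.} Call a critical pair \emph{split} if $\delta\leq E/L$ there. Let $(x',r')$ be split, and let $u$ be an orthonormal basis of $U'$ from Lemma~\ref{lem:key}(i). Then $\int_{B_{6r'}(x')}|\nabla^2u|^2\leq Cm'/L$. For $y\in\bar B_{4r'}(x')$, let $s_y$ be the largest critical radius, if there is one, such that
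\[
\sum_{s_y\leq t\leq r'/K_0}N_{y,t}(u)\geq\gamma .
\]
Take the associated partition. Where $\psi\neq0$, \eqref{eq:noncrit} and Lemma~\ref{lem:green} give $|w-1|\leq C\gamma$.

Sum Lemma~\ref{lem:key}(ii) over the critical radii at $y_i$, use \eqref{eq:noncrit} for the others, and absorb the terms with the factor $L^{-2}$. This gives $\gamma\leq o(1)+C\sum'_t(\delta+H_u^2/E)$. By \eqref{eq:pack}, $\sum m_i\leq C\gamma m'$.

We need the following formula, which is proved in Step 4 without using the induction. Let $w_{y,s}^2$ be the Gram determinant of $u$ for $\|\cdot\|_{y,s}$. For test functions $\chi$ at $(y,s)$,
\begin{equation}\label{eq:flux}
\int\chi\,\cK[u]=w_{y,s}\Bigl(\int\chi\,\nu_{y,s}+o(m(y,s))\Bigr).
\end{equation}
For a test function $\chi$ at $(x',r')$ it yields
\[
\int\chi(R-\nu_{x',r'})=\sum_i\int\chi\chi_i(R-\cK[u])+\int\chi\psi(R-\cK[u])+o(m')=O(\gamma m').
\]
Here the $i$-th term is $O(m_i)$ by \eqref{eq:two} and \eqref{eq:flux}, and the term with $\psi$ is estimated by Lemma~\ref{lem:GB}.

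\step{Step 3: the ball $(x,r)$.} Write $m=m(x,r)$ and $V=V_{x,r}$. For $y\in\bar B_{4r}(x)$, let $s_y\leq r/K_0$ be the largest critical radius, if there is one, that is split or satisfies $\sum_{s_y\leq t\leq r/K_0}E(y,t)\geq\gamma$. Take the associated partition. By \eqref{eq:noncrit} and Lemma~\ref{lem:green}, $\nu_{y_i,s_i}=(1+O(\gamma))\nu(V)$, and $|G-I|\leq C\gamma$ where $\chi\psi\neq0$. Thus
\begin{equation}\label{eq:decomp}
\int\chi(R-\nu(V))=\sum_i\int\chi\chi_i(R-\nu_{y_i,s_i})-\int\chi\psi|\nabla^2V|^2+O\Bigl(\gamma\int|\chi|\nu(V)\Bigr).
\end{equation}
The split balls contribute $O(\gamma m)$ by Step 2. Each other ball satisfies $\sum'_t\delta(y_i,t)\geq\gamma/2L$. So these balls contribute $o(m)$ by \eqref{eq:pack}.

With $\partial_i:=\langle\nabla V_i,\nabla\cdot\rangle$ we have
\begin{equation}\label{eq:christ}
2\nabla^2V_i(\nabla V_j,\nabla V_l)=\partial_jG_{il}+\partial_lG_{ij}-\partial_iG_{jl}.
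\end{equation}
Test $\Delta G_{ij}=2\nu(V_i,V_j)$ with $\phi_{x,8r}$ times the truncation of $G_{ij}-\delta_{ij}$ at level $C\gamma$. By \eqref{eq:liouville} and \eqref{eq:christ}, this gives $\int|\chi|\psi|\nabla^2V|^2\leq C\gamma m+o(m)$. So \eqref{eq:decomp} is $O(\gamma m)$. We close the induction by choosing $L$ large and then $\eps$ small.

\step{Step 4: proof of \eqref{eq:flux}.} After a triangular transformation, $u$ consists of the first $k$ components of $V=V_{y,s}$. Rescale to $s=1$, and compute $Y$ in the Gram-Schmidt frame of $V$. At a point where $G=I$, put $h^l_{ij}=\nabla^2V_l(e_i,e_j)$. There $\langle\nabla_{e_i}e_l,e_j\rangle=h^l_{ij}$ for $j>l$. Since $h^j$ is trace free,
\[
\langle Y,e_j\rangle=2\sum_{i<j}h^i_{ij}-2\sum_{i>j}h^j_{ii}=\frac12\partial_j\tr G+\sum_i\operatorname{sgn}(j-i)\,\partial_iG_{ij}.
\]
At a general point this implies
\[
Y=\frac12\nabla\tr G+\sum_{i,j}\operatorname{sgn}(j-i)\,\partial_iG_{ij}\,\nabla V_j+O\bigl(|G-I|\,|G^{-1}|^C|\nabla^2V|\bigr).
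\]
Pair this with $-\nabla\chi$ and integrate. The first term gives $\int\chi\nu(V)$. The fields $\partial_i$ are divergence free, so the second term gives $\sum_{i<j}\int G_{ij}[\partial_i,\partial_j]\chi$. This is $O(\int_{B_4}|G-I||\nabla^2V|)$. By \eqref{eq:liouville}, it and the error term are $o(\bar E)$.
\end{proof}

\begin{cor}\label{cor:chart}
Let $V$ be an $\eps$-chart, and let $\chi$ be supported in $\bar B_1(p)$ with $|\chi|+|\nabla\chi|\leq1$. Let $H$ be the harmonic replacement of $G$ on $B_3(p)$, and put $\mathcal Q:=\frac14\sum(\partial_jH_{il}+\partial_lH_{ij}-\partial_iH_{jl})^2$.
\begin{enumerate}
\item[\rm(i)] $\int\chi R=\int\chi(\nu(V)-\mathcal Q)+o(\cE)$. In particular, $\mu(B_{1/2}(p))\leq C\cE$.
\item[\rm(ii)] For $u=(V_1,\dots,V_k)$, $\ |\int\chi(\cK[u]-R)|\leq o(1)\mu(B_2(p))+C\int_{B_2(p)}|\nabla^2u|^2$.
\end{enumerate}
\end{cor}
\begin{proof}
Fix a small $\gamma>0$. For $y\in\bar B_1(p)$, let $s_y$ be the largest critical radius with $\sum_{s_y\leq t\leq1}E(y,t)\geq\gamma$, and take the associated partition. As in Step 3, \eqref{eq:decomp} holds and $w_{y_i,s_i}=1+O(\gamma)$. Disjointness gives $\sum m_i\leq C\cE$. It also gives $\sum m_i\leq4\mu(B_2(p))$, by \eqref{eq:two}. By \eqref{eq:chart} and \eqref{eq:flux}, $\int\chi\chi_i(\cK[u]-R)=O(\gamma m_i)$. Together with Lemma~\ref{lem:GB} on $\{\psi\neq0\}$, this proves (ii), since $\gamma$ is arbitrary.

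The sum in \eqref{eq:decomp} is $o(\cE)$ by \eqref{eq:chart}. We have
\begin{equation}\label{eq:H}
\int_{B_3}|G-H|\leq C\cE,\qquad|H-I|+|\nabla H|\leq C\sqrt{\cE}\ \text{ on }B_2 .
\end{equation}
Testing $\Delta(G-H)_{ij}=2\nu(V_i,V_j)$ with a truncation of $(G-H)_{ij}$ gives $\int_{B_1}\psi|\nabla(G-H)|^2\leq C\gamma\cE$. Since $m_i\geq\cE s_i^{n-1}$, the set $\{\psi\neq1\}$ has volume at most $C\sum s_i^n\leq C\eps$. So \eqref{eq:christ} gives $\int\chi\psi|\nabla^2V|^2=\int\chi\mathcal Q+O(\sqrt\gamma\,\cE)$, which proves (i).
\end{proof}

\section{The regular set}

\begin{prop}\label{prop:regular}
Let $M_j$ and $M'_j$ converge to $X$. Near each point of $\cR$ the measures $\mu_j,\mu'_j$ are bounded, and any limits $\mu,\mu'$ agree on $\cR$.
\end{prop}
\begin{proof}
Near a regular point choose $\eps$-charts on $M_j$, with $\eps=\eps(n)$ small. Corollary~\ref{cor:chart}(i) gives the boundedness. Let $V$ be a limit of these charts, and approximate it also by harmonic maps on $M'_j$. For both sequences the Gram matrices converge to that of $V$, and $\nu(V_i,V_l)\vol$ converges to the measure $\frac12\Delta G_{il}$. In this way $\nu$ and $E(x,r)$ are defined on $X$.

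Apply Corollary~\ref{cor:chart}(i) on $B_{4r}(x)$ to both sequences. The terms $\int\chi\nu(V)$ have the same limit. By \eqref{eq:H}, the two limits of $H$ differ by a harmonic function of size $O(\cE)$. So the two limits of $\mathcal Q$ differ by $O(\cE^{3/2})$. Hence
\begin{equation}\label{eq:compare}
\Bigl|\int\phi_{x,r}\,d(\mu-\mu')\Bigr|\leq\Psi\bigl(1-\cV(x,4r)+E(x,8r)\bigr)\,r^kE(x,8r).
\end{equation}
If $x\in\cR$, the blow-ups of $V_{x,r}$ are harmonic on $\R^n$, and they have subquadratic growth by \eqref{eq:transf}. They are therefore linear. Thus the factor $\Psi$ tends to $0$ with $r$.

Let $\lambda=\mu+\mu'+\nu(V)$. We claim that for $\lambda$-a.e.\ $x\in\cR$ there are arbitrarily small $r$ with
\begin{equation}\label{eq:doubling}
r^kE(x,8r)+\lambda(B_{8r}(x))\leq C(x)\lambda(B_{r/2}(x)).
\end{equation}
Suppose first that $E(x,s)/s$ is unbounded. Its small record radii are critical for both sequences, for large $j$. If $r/2$ is such a radius, \eqref{eq:doubling} follows from \eqref{eq:two}.

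Otherwise $\sum_sE(x,s)<\infty$. By Lemma~\ref{lem:green}, the norms $\|\cdot\|_{x,s}$ on $U$ are then uniformly equivalent, so $r^kE(x,8r)\leq C(x)\lambda(B_{8r}(x))$. If there were no small doubling radii, we would have $\lambda(B_r(x))=O(r^{n+1})$. This happens only on a $\lambda$-null set, and the claim follows.

By the $5r$-covering lemma, Lebesgue's differentiation theorem holds for $\lambda$ along doubling balls. So \eqref{eq:compare} and \eqref{eq:doubling} give $d(\mu-\mu')/d\lambda=0$ $\lambda$-a.e.\ on $\cR$.
\end{proof}

\begin{cor}\label{cor:product}
\begin{enumerate}
\item[\rm(i)] Let $M_j\to\R^k\times\Sigma$, with $\Ric\geq0$ on larger and larger balls. Then $\Sigma$ is an Alexandrov surface of non-negative curvature. If $\kappa_\Sigma$ is its curvature measure, the limit of $\mu_j$ equals $dz\otimes2\kappa_\Sigma$ on the regular set.
\item[\rm(ii)] If $M_j\to\cC_\beta$ and $\theta=1-\beta$ is small, every limit of $\mu_j$ is a measure $\e\,dz$ on the axis with $|\e-4\pi\theta|\leq\Psi(\theta)\theta$.
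\end{enumerate}
\end{cor}
\begin{proof}
The space $\Sigma$ is a non-collapsed ${\rm RCD}(0,2)$-space, hence an Alexandrov surface \cite{LS}. It has no boundary and has quadratic volume growth. Such a surface is a limit of smooth surfaces of non-negative curvature, and the curvature measures converge weakly \cite{Al}. Comparison with their products with $\R^k$ gives (i).

On $\cC_\beta$, with cone metric $d\rho^2+\beta^2\rho^2d\vartheta^2$, the harmonic map $(z,\rho^{1/\beta}e^{i\vartheta})$ has $E(x,r)\leq C\theta$ for all $r$ and all $x$ on the axis. Apply \eqref{eq:compare} with $\mu'=4\pi\theta\,dz$ and let $r\to0$.
\end{proof}

\section{Cones of codimension two}\label{sec:cones}

Put $F_-(\beta):=4\pi(1-\beta)$ and $F_+(\beta):=2\pi(\beta^{-1}-\beta)$. Since \eqref{eq:morrey} is not yet available, we allow a normalization. Fix $\lambda\in[0,1]$. Call $(M_j,p_j,\Lambda_j)$ \emph{admissible} if $\Lambda_j\geq1$, $1/\Lambda_j\to\lambda$, and on balls about $p_j$ with radii tending to infinity we have $\Ric\geq0$ and $\mu_j(B_r(x))\leq\Lambda_jr^k$. Let $\hat\mu$ denote a limit of $\mu_j/\Lambda_j$. By a diagonal argument, blow-ups of $\hat\mu$ again come from admissible sequences.

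\begin{lem}\label{lem:density}
Let $\hat\mu$ be a measure on a limit space with $\hat\mu(B_r(x))\leq Cr^k$ locally. Then $\hat\mu|_{\cS}=\e\,\cH^k|_{\cS}$, and $\e(x)=\lim_{r\to0}\hat\mu(B_r(x))/\omega_kr^k$ for $\cH^k$-a.e.\ $x\in\cS$.
\end{lem}
\begin{proof}
We have $\hat\mu\ll\cH^k$. At $\cH^k$-a.e.\ point of the rectifiable set $A=\{\Theta\leq1-\eps\}$, the measure $\cH^k|_A$ has density $1$ \cite{Ki}, and $\hat\mu|_{X\setminus A}$ has density $0$ \cite[2.10.19]{Fe}. Now differentiate $\hat\mu|_A$ with respect to $\cH^k|_A$.
\end{proof}

If the limit is $\cC_\beta$, then $\hat\mu$ is a measure $\e\,dz$ on the axis, by Corollary~\ref{cor:product}(i). Say that $\beta$ \emph{has error $\xi$} if, for every admissible sequence with this limit,
\[
\lambda F_-(\beta)-\xi(1-\beta)\leq\e\leq\lambda F_+(\beta)+\xi(1-\beta)\qquad\text{a.e.}
\]

\begin{prop}\label{prop:cones}
Every $\beta\in\,]0,1[$ has error $0$.
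\end{prop}

We deduce this from the following lemma.

\begin{lem}\label{lem:step}
Let $\beta$ lie in a compact interval $J\subset\,]0,1[$, let $\xi\leq1$, and let $\eta$ be small in terms of $n,J$. If all numbers in $[\beta+\eta,1[$ have error $\xi$, then $\beta$ has error $(1+2\eta/\beta)\xi+\eta\Psi(\eta)$. The function $\Psi$ depends only on $n,J$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:cones}]
Fix $\beta_*$ and a small $\xi_0>0$. By Corollary~\ref{cor:product}(ii), there is $\beta_0<1$ such that all $\beta\geq\beta_0$ have error $\xi_0$. Apply Lemma~\ref{lem:step} on $J=[\beta_*,\beta_0]$ at most $2/\eta$ times. Then $\beta_*$ has error $e^{4/\beta_*}(\xi_0+2\Psi(\eta))$. Let $\eta\to0$, and then $\xi_0\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Constants now depend on $n,J$. We write $\Psi=\Psi(\eta)$ and $\gamma=\eta^{1/4}$. All statements are for large $j$, and $o(1)$ refers to $j\to\infty$.

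\step{Step 1: the axis.} Choose $\eps_j\to0$ and harmonic maps $u:B_{1/\eps_j}(p_j)\to\R^k$ converging to the projection, with $|\nabla u|\leq C$ and $\int\nu(u)\leq\eps_j^2$.

Suppose that rescalings of $M_j$ converge to a product $\R^k\times\Sigma$, and $u$ to an invertible linear function of the first factor. Then the level sets of $u$ converge to the slices. Indeed, regular points are dense, and near such a point $u$ extends to a chart, whose image contains a ball.

For $|z|\leq20$ put
\[
\cV_*(z,r):=\min\{\cV(x,r):x\in\bar B_{100}(p_j),\ u(x)=z\}.
\]
This is continuous and non-increasing in $r$. It tends to $1$ as $r\to0$, and to $\beta$ as $j\to\infty$. Let $x_z$ be a measurably chosen minimizer at a radius where $\cV_*(z,\cdot)=\beta+2\eta$. Then
\begin{equation}\label{eq:pinch}
\cV_*(z,r)<\beta+2\eta\quad\Longrightarrow\quad\cV(x_z,r)\leq\beta+2\eta .
\end{equation}

Let $Q_0\subset\R^k$ be a cube of diameter $1$ centred at $0$. For a dyadic subcube $Q$ with centre $z_Q$ and diameter $\ell_Q$, put $x_Q=x_{z_Q}$ and $N_Q=N_{x_Q,8\ell_Q}(u)$. Call $Q$ \emph{active} if it and all its ancestors satisfy
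\begin{equation}\label{eq:active}
\cV_*(z_Q,\ell_Q)\leq\beta+\eta,\qquad N_Q\leq\eps_j,\qquad\sum_{Q'\supseteq Q}N_{Q'}\leq\gamma .
\end{equation}
There are finitely many active cubes, and each fixed cube is active for large $j$.

For fixed $L$, call $(z,r)$ a \emph{neck pair} if $\ell_Q\leq r\leq1$ and $\dist(z,Q)\leq Lr$ for some active $Q$. Let $G_{z,r}$ be the mean Gram matrix of $u$ on $B_r(x_z)$. The following hold uniformly over neck pairs, with $C$ and $\Psi$ independent of $L$.
\begin{enumerate}
\item[(a)] $N_{x_z,r}(u)=o(1)$, $|G_{z,r}-I|\leq C\gamma$ and $\cV(x_z,r)\leq\beta+2\eta$.
\item[(b)] At scale $r$, $(M_j,x_z,u-z)$ is $\Psi$-close to $\cC_\beta$ with a point of its axis and the projection. Every $y\in\bar B_{100}(p_j)$ with $\cV(y,r)\leq\beta+2\eta$ satisfies
\[
\bigl|d(y,x_z)-|u(y)-z|\bigr|\leq\Psi\cdot(r+|u(y)-z|).
\]
\item[(c)] At scale $r$, $(M_j,x_z)$ subconverges to a product as above. For $s\in\{r/2,r\}$, the function $\min\{\cV_*(\cdot,s),\beta+2\eta\}$ has oscillation $o(1)$ on $B_{2Lr}(z)$.
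\end{enumerate}

We first check that (a), at all radii $\geq r$, implies (b) and (c). The product structure is the splitting theorem. If also $\eta\to0$, the limit is a volume cone of density $\beta$, hence it is $\cC_\beta$. In $\cC_\beta$ only points of the axis satisfy $\cV(\cdot,1)\leq\beta$. Using this at scale $\max\{r,d(y,x_z)\}$ gives (b). By (b), the relevant competitors for $\cV_*$ stay at bounded rescaled distance. So translation invariance of the product gives (c).

We prove (a) by induction down the tree. Let $Q$ be active, with $d(x_Q,x_{Q'})\leq\ell_{Q'}$ for all $Q'\supseteq Q$. By \eqref{eq:pinch}, \eqref{eq:active} and Lemma~\ref{lem:green}, (a) holds for $(z_Q,r)$ with $r\geq\ell_Q$. If $\dist(z,Q)\leq Lr$, then (c) and \eqref{eq:pinch} give $\cV(x_z,r)\leq\beta+2\eta$. By (b), $d(x_z,x_Q)\leq CLr$, and this gives (a) for $(z,r)$. Finally, (b) at the centres of $Q$ and its ancestors gives the induction hypothesis for the children of $Q$. No error accumulates in this argument.

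\step{Step 2: a local inequality.} Put $\sd(y):=\inf_zd(y,x_z)$ and $T_r:=\{\sd\leq\eta r\}$. At a neck pair, $\sd$ is within $\Psi r$ of the distance to the axis. Write $b_z=b_{x_z,64r}$ and $D_z=D(x_z,64r)$. We claim that for a neck pair $(z_0,r)$ with $|z_0|\leq5$, and $z,z'\in B_{10r}(z_0)$,
\begin{equation}\label{eq:local}
r^{-n}\int_{T_r\cap B_{8r}(x_{z_0})}\bigl|\nu(b_z-b_{z'})-\nu((z-z')\cdot u)\bigr|\leq\Psi\cdot\bigl(D_z+D_{z'}+N_{x_{z_0},80r}(u)\bigr).
\end{equation}

Let $r=1$ and $x=x_{z_0}$. Write $b_z-b_{z'}=a\cdot u+h$, with $h$ orthogonal to $u$ for $\|\cdot\|_{x,40}$. By (b), $|a-(z'-z)|\leq\Psi$. Moreover, $\|h\|_{x,40}^2\leq CN_{x,80}(h)$. Otherwise, by \eqref{eq:kato}, we would obtain as $\eta\to0$ a non-zero parallel vector field off the axis of $\cC_\beta$ that is orthogonal to the axis. This is impossible for $\beta\in J$.

By Lemma~\ref{lem:cone}(i) it follows that $\sup_{B_{20}(x)}|\nabla h|^2\leq C(D_z+D_{z'}+N_{x,80}(u))$. The axis has capacity zero. So there is $\phi$, supported in $B_{20}(x)$ and equal to $1$ on $T_1\cap B_8(x)$, with $\int|\nabla\phi|^2\leq\Psi$. Now \eqref{eq:cacc} for $h$ and the Cauchy-Schwarz inequality give \eqref{eq:local}.

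\step{Step 3: the stopping scale.} Average \eqref{eq:local} over $z,z'$. For active $Q$ and $r=\ell_Q$ we get
\[
N_Q\leq C\fint_{B_{10r}(z_Q)}D_z\,dz+\Psi N_{x_Q,80r}(u)+Cr^{-k}\int_{B_{8r}(x_Q)\setminus T_r}\nu(u).
\]
Multiply by $|Q|$ and sum over the active subcubes of an active cube $Q_*$. By (a), the first terms telescope to at most $C\eta|Q_*|$. The second term is at most $C\Psi N_{Q'}$, where $Q'$ is the fifth ancestor. So these terms are absorbed, up to $o(|Q_*|)$. Each point occurs in at most $C\log(1/\eta)$ of the last integrals, so these contribute $o(|Q_*|)$. Thus
\[
\sum_{Q\subset Q_*\text{ active}}N_Q|Q|\leq C\eta|Q_*|.
\]
For $S:=\sum_{Q\text{ active}}N_Q1_Q$ this implies
\[
\int S^2\leq2\sum_{Q_*}N_{Q_*}\sum_{Q\subset Q_*}N_Q|Q|\leq C\eta^2 .
\]

The maximal non-active cubes tile $Q_0$. Those that violate the second condition of \eqref{eq:active} have total measure at most $C\eps_j$, by the maximal inequality for $u_*(\nu(u)\vol)$. Among the others, those that violate the third condition lie in $\{S\geq\gamma/2\}$, which has measure at most $C\eta^{3/2}$. The remaining cubes violate the first condition.

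Let $K$ be a large integer, and put
\[
\varrho_0(z):=\min_{Q\text{ active}}\bigl(\ell_Q+4^{-K^2}\dist(z,Q)\bigr).
\]
Then $(z,r)$ is a neck pair for $\varrho_0(z)\leq r\leq1$. By (c), $\cV_*(z,\varrho_0(z)/2)\geq\beta+\eta-o(1)$ on the remaining cubes. By the pigeonhole principle, there is $l\in\{1,\dots,K\}$ such that $\varrho:=2^{Kl}\varrho_0$ satisfies
\[
\int_{Q_0}\bigl(\cV(x_z,2^{-K}\varrho(z))-\cV(x_z,2^K\varrho(z))\bigr)\,dz\leq C/K .
\]
The function $\varrho$ is $2^{-K^2}$-Lipschitz and tends to $0$ uniformly on $Q_0$. Call $z$ \emph{good} if it lies in a remaining cube and the last integrand is at most $K^{-1/2}$.

From now on, $o(1)$ refers to $j\to\infty$ followed by $K\to\infty$. The set $Z$ of points of $Q_0$ that are not good has measure at most $C\eta^{3/2}+o(1)$. Put
\[
\beta'(z):=\cV(x_z,\varrho(z))\in[\beta-o(1),\beta+2\eta],\qquad w(z):=(\det G_{z,\varrho(z)})^{1/2}.
\]
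For good $z$, the space $(M_j,x_z)$ at scale $\varrho(z)$ is $o(1)$-close to $\cC_{\beta'(z)}$.

\step{Step 4: the area of the axis.} Fix a non-zero Lipschitz function $\zeta\geq0$ with compact support in the interior of $Q_0$. We claim that $w\leq1+o(1)$ and
\begin{equation}\label{eq:area}
\int\zeta\,(w^{-1}-1)\,dz\leq\beta^{-1}\int\zeta\,(\beta'-\beta)\,dz+\eta\Psi+o(1).
\end{equation}
We compare both sides with the finite quantity
\[
\cN:=\int_0^1\frac{dr}r\int_{T_r\cap\{4\varrho(u)\leq r\}}\zeta(u)\,\nu(u).
\]
Write $d_z=d(x_z,\cdot)$. For a fixed Lipschitz function $\theta\geq0$ with bounded support,
\begin{equation}\label{eq:fubini}
\int\zeta(z)\int_{\varrho(z)}^1\frac{dr}{r^{k+1}}\Bigl(\int\theta(d_z/r)\,\nu(u)\Bigr)dz=\Bigl(\int_{\R^k}\theta(|z|)\,dz+O(\Psi)\Bigr)\cN+o(1).
\end{equation}
Indeed, the complements of the sets $T_r$ contribute at most $C\log(1/\eta)\eps_j^2$. By (a), any bounded number of dyadic scales contributes $o(1)$, and so do the errors $\zeta(z)-\zeta(u)=O(r)$. On $T_r$ we have $d_z=|z-u|+O(\Psi r)$, and Fubini's theorem applies.

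Fix $\chi\in C_c^\infty(]1,2[)$ with $\chi\geq0$ and $\int\chi(t)t^{n-1}dt=1$. Apply Lemma~\ref{lem:green} on $B_1(x_z)$. It gives $G_{z,\varrho}\leq(1+o(1))I$, and with (a),
\[
w^{-1}-1\leq\frac{1+C\gamma}2\tr(I-G_{z,\varrho})+o(1)=(1+C\gamma)\int\cG_\varrho\,\nu(u)+o(1).
\]
Where $\varrho/\eta\leq d_z\leq\eta$, we have $\cG_\varrho=(1+O(\Psi))\,d_z^{-k}/(kn\omega_n\beta)$. This follows from (b) by compactness, because $d^{-k}/(kn\omega_n\beta)$ is the only solution of $-\Delta\cG=\delta_0$ on $\cC_\beta$ that is bounded by $Cd^{-k}$. Take $\theta(t)=t^2\chi(t)$ in \eqref{eq:fubini}, and use $\int_0^\infty\theta(d/r)r^{-k-1}dr=d^{-k}$ and $n\omega_n=2\pi\omega_k$. We obtain
\begin{equation}\label{eq:area1}
\int\zeta\,(w^{-1}-1)\,dz\leq\Bigl(\frac1{2\pi\beta}+\Psi\Bigr)\cN+o(1).
\end{equation}

Next fix $r$ and a point $y$ in the domain of integration of $\cN$. Let $\mathbb P$ be the probability measure proportional to $\chi(|z-u(y)|/r)\,dz$. The variance of $(\nabla^2b_z-g,\nabla b_z)(y)$ for the form $|\cdot|^2+\Ric$ is at most its second moment. That is, at $y$,
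\[
\frac12\iint\nu(b_z-b_{z'})\,d\mathbb P(z)\,d\mathbb P(z')\leq\int\nu^\circ(b_z)\,d\mathbb P(z).
\]
If $b_z-b_{z'}$ is replaced by $(z-z')\cdot u$, this inequality reads
\[
\omega_k\,\nu(u)\leq r^{-n}\int\chi(|z-u(y)|/r)\,\nu^\circ(b_z)\,dz .
\]
The cost of the replacement is given by \eqref{eq:local}. Replacing $|z-u(y)|$ by $d_z(y)$ costs a further $\Psi D_z$. Integrate in $y$ and $r$. The errors containing $D_z$ telescope, and those containing $N$ are controlled by \eqref{eq:fubini}. Therefore
\[
\omega_k\cN\leq\int\zeta(z)A(z)\,dz+\Psi\cdot(\eta+\cN)+o(1),\qquad A(z):=\int_{\varrho(z)}^1\frac{dr}{r^{n+1}}\int\chi(d_z/r)\,\nu^\circ(b_z).
\]

Put $f(s)=\int_s^{s/\varrho(z)}\chi(t)t^{n-1}dt$. By Lemma~\ref{lem:cone}(ii),
\[
A(z)=\int d_z^{-n}\bigl(f(d_z)-d_zf'(d_z)\bigr)\,d\sigma_{x_z}+O(\eta\Psi).
\]
The function $f$ is supported in $[\varrho,2]$, takes values in $[0,1]$ and is non-decreasing on $[0,1]$. Also $\sigma_{x_z}(B_2(x_z))=o(1)$. So \eqref{eq:sigma} gives
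\[
A(z)\leq\int_{\{\varrho\leq d_z\leq1\}}d_z^{-n}\,d\sigma_{x_z}+\eta\Psi+o(1)\leq n\omega_n(\beta'(z)-\beta)+\eta\Psi+o(1).
\]
Hence $\cN\leq2\pi\int\zeta(\beta'-\beta)\,dz+\eta\Psi+o(1)$. With \eqref{eq:area1} this proves \eqref{eq:area}.

\step{Step 5: the curvature away from the axis.} Cover the support of $\zeta$ by balls $\mathsf B_i=B_{\varrho_i}(z_i)\subset\R^k$ of bounded overlap, where $\varrho_i=\varrho(z_i)$. Write $\zeta=\sum a_i$, with $a_i\geq0$ supported in $\mathsf B_i$ and $|\nabla a_i|\leq C/\varrho_i$. Put
\[
c_0:=\phi_{p_j,10},\qquad c_i:=\phi_{x_{z_i},10\varrho_i},\qquad\psi:=\sum_ia_i(u)(c_0-c_i).
\]
We claim that
\begin{equation}\label{eq:shed}
\int\psi R=4\pi\int\zeta\,(\beta'-\beta)\,dz+O(\eta\Psi)+o(1).
\end{equation}

By (b), $\psi$ is supported in $\{\sd>\varrho(u)\}$. Cover its support by Whitney balls $W$ of radius $\kappa\sd$, where $\kappa$ is a small constant, and take a partition of unity $(\phi_W)$. By (b), a normalization of $u$ extends to a $\Psi$-chart on $100W$. In particular, $\cK[u]$ is defined near the support of $\psi$.

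To write $\cK[u]$ as a divergence we need a global field $e_{n-1}$. Let $v_W$ be the harmonic replacement of $\sd$ on $100W$. It is close to an affine function with radial gradient, and so is any convex combination of the $v_W$ over balls that meet. Such a combination forms part of a chart together with $u$. By \eqref{eq:pointwise}, the projection of $\sum\phi_W\nabla v_W$ to $\ker du$ vanishes nowhere. Moreover, the inverse of its length has bounded $L^q$-means on the balls $W$, for any fixed $q$, if $\kappa$ and then $\eta$ are small. Let $e_{n-1}$ be the normalized projection, and define $Y$ with it. The sign of $e_n$ plays no role.

By (a) and the bound for $du(Y)$ in Lemma~\ref{lem:GB}, derivatives of $a_i$ contribute $o(1)$. So
\[
\int\psi\,\cK[u]=\sum_i\int a_i(u)\langle\nabla c_i,Y\rangle-\int\zeta(u)\langle\nabla c_0,Y\rangle+o(1).
\]
The $i$-th term is $O(\varrho_i^k)$. Suppose that $\mathsf B_i$ contains a good $z$, and pass to the limit $\cC_{\beta'(z)}$ at scale $\varrho_i$. The field $Y$ is linear in $\nabla^2u,\nabla^2v_W,\nabla\phi_W$, with coefficients converging strongly in $L^4$, so it converges weakly. In the limit, $e_{n-1}$ makes a small angle with the radial field $\partial_\rho$. By Lemma~\ref{lem:GB} and Stokes' theorem, we may compute the integral with $e_{n-1}=\partial_\rho$, for which $Y=-2w\,\partial_\rho/\rho$. The result is $4\pi\beta'(z)\int a_i\,dz$. Thus for every $i$,
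\[
\int a_i(u)\langle\nabla c_i,Y\rangle=4\pi\int a_i\beta'\,dz+O(|Z\cap\mathsf B_i|)+o(\varrho_i^k).
\]
In the same way, the term with $c_0$ tends to $4\pi\beta\int\zeta\,dz$. This proves \eqref{eq:shed} with $\cK[u]$ in place of $R$.

By Corollary~\ref{cor:chart}(ii), with $r_W$ the radius of $W$,
\[
\Bigl|\int\psi\,(\cK[u]-R)\Bigr|\leq\Psi\sum_W\sup_W(\psi+r_W|\nabla\psi|)\,\mu(2W)+o(1).
\]
By Corollary~\ref{cor:chart}(i), $\mu(2W)\leq Cr_W^k$. It is $o(r_W^k)$ if $r_W$ is bounded below, or if $W$ lies at scale $\varrho_i$ over a ball $\mathsf B_i$ containing a good point. So the balls near the transition regions of the $c_i$ and $c_0$ contribute at most $C|Z|+o(1)$ to the sum. On the doubles of the other balls $\psi=\zeta(u)$, and these contribute at most $C\int\psi R+C\sum r_W\mu(2W)$. There are at most $Cr^{-k}$ balls with $r_W\simeq r$, so the last sum is $o(1)$. Absorbing $C\Psi\int\psi R$ gives \eqref{eq:shed}.

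\step{Step 6: the curvature near the axis.} Let $z\in\mathsf B_i$ be good. With $K$ fixed, pass to a limit $\R^k\times\Sigma$ at scale $\varrho_i$. By Step 3, all volume densities in this limit are at least $\beta+\eta$. The singular points of $\Sigma$ are the atoms of $\kappa_\Sigma$, and they have mass $2\pi(1-\Theta)$. The hypothesis and Lemma~\ref{lem:density} bound $\hat\mu$ over these points. Corollary~\ref{cor:product}(i) determines $\hat\mu$ elsewhere.

The ratio $F_+(1-\theta)/\theta$ is increasing in $\theta$ and at least $4\pi$. Hence, over a set $A\subset\Sigma$ with $\kappa_\Sigma(A)=2\pi\theta$, the mass of $\hat\mu$ per unit area of $\R^k$ lies between $\lambda F_-(1-\theta)-\xi\theta$ and $\lambda F_+(1-\theta)+\xi\theta$. For the balls of radii $1$ and $20$ about the base point, $\theta=1-\beta'(z)+o(1)$ as $K\to\infty$. The map $u$ multiplies areas of $\R^k$ by $w(z)$. For every $i$, admissibility gives $\Lambda_j^{-1}\int a_i(u)c_iR\leq C\varrho_i^k$, which takes care of $Z$.

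Now use $\zeta(u)c_0=\psi+\sum a_i(u)c_i$ and \eqref{eq:shed}. Up to errors $\eta\Psi+o(1)$,
\begin{align*}
\int\zeta\,\e\,dz&\geq\int\zeta\,\bigl[4\pi\lambda(\beta'-\beta)+\lambda F_-(\beta')-\xi(1-\beta')\bigr]\,dz,\\
\int\zeta\,\e\,dz&\leq\int\zeta\,\bigl[4\pi\lambda(\beta'-\beta)+w^{-1}\bigl(\lambda F_+(\beta')+\xi(1-\beta')\bigr)\bigr]\,dz .
\end{align*}
In the first line we used $w\leq1+o(1)$ and $\hat\mu\geq0$. Its bracket is at least $\lambda F_-(\beta)-\xi(1-\beta)-o(1)$. In the second line we expand $F_+$ at $\beta$ and use \eqref{eq:area}. The first order terms cancel, because
\[
4\pi+F_+'(\beta)+F_+(\beta)/\beta=0 .
\]
What remains is $[\lambda F_+(\beta)+(1+2\eta/\beta)\xi(1-\beta)]\int\zeta\,dz+\eta\Psi+o(1)$. These bounds also apply to all translates and dilates of the sequence. Taking Lebesgue points of $\e$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

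\begin{lem}\label{lem:morrey}
If $\Ric\geq0$ and $\cV\geq v$ in $B_1(p)$, then $\mu(B_r(x))\leq C(n,v)r^k$ whenever $B_{100r}(x)\subset B_1(p)$.
\end{lem}
\begin{proof}
On each manifold the best constant $\Lambda$ is finite. Suppose that $\Lambda_j\to\infty$ along a sequence. Rescale a ball on which the ratio is at least $\Lambda_j/2$ to radius $1$. A limit $\hat\mu$ of $\mu_j/\Lambda_j$ on $B_2$ is then non-zero. By Corollary~\ref{cor:chart}(i), it vanishes near every regular point. By Lemma~\ref{lem:density} and Proposition~\ref{prop:cones} with $\lambda=0$, it also vanishes on $\cS$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale so that $\Ric_j\geq-1/2$. Fix $t_0>0$ with $n\sin^2t_0\leq1/2$. Let $f$ be a smooth positive function that equals $\cos t$ for $|t|\leq t_0$ and is constant for large $|t|$. The metrics $dt^2+f^2g_j$ on $\R\times M_j$ are complete, non-collapsed and have a uniform lower Ricci bound. They converge to the corresponding warped product over $X$, whose density at $(t,x)$ is $\Theta(x)$. For $|t|\leq t_0$ their Ricci tensors are
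\[
n\,dt^2+\Ric_j+(1-n\sin^2t)g_j\geq0 .
\]
Their scalar curvature measures are $f^{n-2}dt\otimes\mu_j+h(t)\,dt\otimes\vol_j$, with a fixed smooth function $h$.

We apply the preceding sections to these manifolds, in dimension $n+1$. Lemma~\ref{lem:morrey} and the lower bound on $R_j$ give \eqref{eq:morrey}. Proposition~\ref{prop:regular} and volume convergence give (i).

Let $x\in\cS$ have the unique tangent cone $\cC_\beta$. The blow-ups of the limit measure at $(0,x)$ are the products of $dt$ with the blow-ups of $\mu$ at $x$. Proposition~\ref{prop:cones}, with constant $\Lambda_j$, shows that all limit points of $\mu(B_r(x))/\omega_{n-2}r^{n-2}$ as $r\to0$ lie in $[F_-(\beta),F_+(\beta)]$. Lemma~\ref{lem:density}, applied to $\mu+C\cH^n\geq0$, gives (ii). The last assertion is Example~\ref{ex:sharp}.
\end{proof}

\section{Proof of Corollary~\ref{cor:main}}

If $\cH^{n-2}(\cS)=0$, every subsequential limit equals ${\bf R}_X$. If $X$ is smooth, the constant sequence identifies ${\bf R}_X$ with $R_X\vol_X$. This proves (i). Assertion (ii) follows from \eqref{eq:morrey} and the lower bound in \eqref{eq:main}.

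In (iii) we have $|\Ric_j-Kg_j|\leq R_j-nK$, and the integral of the right side tends to $0$ by (i). The Weitzenb\"ock and Duhamel formulas give
\[
e^{-Kt}P_t^{\rm B}-P_t^{\rm HK}=\int_0^te^{-K(t-s)}P_{t-s}^{\rm B}(\Ric-K)P_s^{\rm HK}\,ds .
\]
By \cite{HSU}, $P_{t-s}^{\rm B}$ is a contraction on $L^1$, and $P_s^{\rm HK}$ has norm at most $e^{-Ks}$ on $L^\infty$. The norm in (iii) is therefore at most $te^{-Kt}\int(R_j-nK)\,d\vol_j$. \qed

\section{Examples}

\begin{example}[All densities occur]\label{ex:sharp}
It suffices to treat $n=3$ and to multiply by $\R^{n-3}$. Products of $\R$ with smoothed cones give $\e=4\pi(1-\beta)$. For the other values we lengthen the axis slowly over many scales. Slowly varying warping functions are used in \cite{LNN} to shorten an axis under scalar curvature bounds, and warped metrics also underlie the collapsing examples of \cite{Xu}.

Fix $\alpha\in\,]0,1]$. Consider the function that equals $\beta^{-\alpha}$ for $t\leq-j$, equals $1$ for $t\geq0$, and is affine in between. Let $A$ be its convolution with a fixed mollifier supported in $[-1,1]$. Put $\sigma=\beta A^{1/\alpha}\in[\beta,1]$, and define $B$ by $\dot B=\sigma B$, $B(0)=1$. Let
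\[
g_j=A^2dz^2+B^2(dt^2+d\vartheta^2),\qquad\vartheta\in\R/2\pi\mathbb Z .
\]
For $t\leq-j-1$ this is the product of a line with a flat punctured disc. So $g_j$ extends to a complete smooth metric on $\R^3$.

With $a=-\dot A/A\geq0$, the eigenvalues of $B^2\Ric$ in the directions $z,\vartheta,t$ are
\[
-\ddot A/A,\qquad(\alpha^{-1}+1)\sigma a,\qquad(\alpha^{-1}-1)\sigma a-\ddot A/A .
\]
We have $\ddot A\leq0$ outside $[-1,1]$, and $|\ddot A|\leq C/j$ everywhere. Hence $\Ric\geq-C/j$.

As $j\to\infty$, $A\to1$ and $\sigma\to\beta$ smoothly on compact $t$-intervals. The region $\{t\leq-T\}$ lies within distance $e^{-\beta T}/\beta$ of the axis, and it contains no shortcuts along the axis because $A\geq1$. Thus $(\R^3,g_j)\to\cC_\beta$.

Finally, $R_j\vol_j=-2(A\dot\sigma+\ddot A)\,dt\,d\vartheta\,dz$. This measure concentrates on the axis, and its mass per unit of $z$ is
\[
\e=4\pi\int_\beta^1(\sigma/\beta)^\alpha\,d\sigma .
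\]
This depends continuously on $\alpha$. It tends to $4\pi(1-\beta)$ as $\alpha\to0$, and equals $2\pi(\beta^{-1}-\beta)$ for $\alpha=1$.
\end{example}

\begin{example}[The form of ${\bf R}_X$]\label{ex:cantor}
In \cite[Conjecture~2.20]{Na}, ${\bf R}_X$ is the sum of an absolutely continuous measure and an $(n-1)$-rectifiable one. This fails for an elementary reason. Let $B$ be increasing and concave, with $B(r)=r$ near $0$, and let $-B''$ be a small multiple of a Cantor measure. The product of $\R^{n-2}$ with the surface $dr^2+B^2d\vartheta^2$ has no singular points. Smoothing $B$ shows that ${\bf R}_X=-2B''(dr)\,d\vartheta\,dz$, which is of neither type.
\end{example}

\end{document}
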